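\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Planar Heat Equations with Measurable Coefficients]{Null Controllability of Planar Heat Equations with Measurable Coefficients of Contrast Less Than Four}
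\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation $\rho(x)\pa_ty-\dv(A(x)\nabla y)=\mathbf 1_\omega f$ in a bounded planar $C^1$ domain, where the density $\rho$ and the symmetric matrix $A$ are only bounded, measurable and uniformly positive. If the eigenvalues of $A$ lie in an interval $[a,b]$ with $b<4a$, we prove null controllability from every open set in every time. The cost is uniform over all such media, and the contrast of $\rho$ is unrestricted. The result follows from a spectral inequality, with an explicit exponent, that holds for every contrast. The proof constructs Green's functions for spectral parameters on the spectrum and approximates them by rational functions of low degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}

Let $\Omega\subset\R^2$ be a bounded connected $C^1$ domain and let $\omega\subset\Omega$ be open and nonempty. We study the control system
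\begin{equation}\label{heat}
\left\{
\begin{aligned}
\rho(x)\pa_ty-\dv(A(x)\nabla y)&=\mathbf 1_\omega f&&\text{in }\Omega\times(0,T),\\
y&=0&&\text{on }\pa\Omega\times(0,T),\\
y(\cdot,0)&=y_0&&\text{in }\Omega.
\end{aligned}
\right.
\end{equation}
The coefficients are real and measurable, and satisfy the following conditions.
\begin{itemize}
\item Symmetry and ellipticity: for some $\mu\in(0,1)$,
\begin{equation}\label{ell}
A=A^T,\qquad \mu I\le A\le\mu^{-1}I,\qquad \mu\le\rho\le\mu^{-1}.
\end{equation}
\item Local contrast: for some $K\ge1$, there are finitely many open sets $U_j$ covering $\ol\Omega$ and constant positive definite matrices $A_j$ such that
\begin{equation}\label{contrast}
K^{-1}A_j\le A\le KA_j\quad\text{a.e. in }U_j\cap\Omega.
\end{equation}
\end{itemize}
If the eigenvalues of $A$ lie in $[a,b]$, then \eqref{contrast} holds with the single matrix $\sqrt{ab}\,I$ and $K=\sqrt{b/a}$.

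System \eqref{heat} is null controllable if, for each $y_0\in L^2(\Omega)$, some $f\in L^2$ gives $y(\cdot,T)=0$. For smooth coefficients this was proved in all dimensions by Lebeau--Robbiano \cite{LR95} and Fursikov--Imanuvilov \cite{FI96}. Lipschitz coefficients suffice; see Burq--Moyano \cite{BM23}. Le Rousseau--Robbiano \cite{LRR10} allowed jumps across a smooth interface. Recent work treats rough lower-order terms and measurable control sets \cite{LT26,WZ26}. These results all use regularity of the principal part, at least away from an interface.

Without regularity, the answer depends on the dimension. In dimension one, Alessandrini--Escauriaza \cite{AE08} proved null controllability for all bounded measurable coefficients; see also \cite{BT26}. In dimension three or more, Filonov \cite{Fil01} constructed H\"older continuous matrices with a compactly supported eigenfunction, so null controllability fails. The plane is the remaining case. There a single eigenfunction has the unique continuation property. However, the usual treatment of sums of eigenfunctions adds one variable, and unique continuation is not available for measurable coefficients in three variables.

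We solve the planar problem for $K<2$. Put $P=-\dv(A\nabla)$, and let $L=\rho^{-1}P$ with the Dirichlet condition. This operator is self-adjoint in $L^2(\Omega,\rho\ud x)$. Let $E_\lambda$ be the span of its eigenfunctions with eigenvalues at most $\lambda$. The first result holds for every $K$.

\begin{thm}\label{thm-spectral}
Assume \eqref{ell} and \eqref{contrast}, and let
\[
\gamma>\max\left\{\frac12+\frac K4,\ \frac K2\right\}.
\]
Then, for all $\lambda\ge1$ and $u\in E_\lambda$,
\begin{equation}\label{spectral}
\|u\|_{L^2(\Omega)}\le C\exp\{C\lambda^\gamma\}\|u\|_{L^2(\omega)}.
\end{equation}
The constant $C$ depends only on $\Omega$, $\omega$, $\mu$, $K$, $\gamma$ and the family $(U_j,A_j)$.
\end{thm}

For $K<2$ we may take $\gamma<1$, which leads to the main result.

\begin{thm}\label{thm-control}
Assume \eqref{ell} and \eqref{contrast} with $K<2$, and let $\gamma\in(\frac12+\frac K4,1)$. For every $T>0$ and $y_0\in L^2(\Omega)$ there is a control $f$ such that the solution of \eqref{heat} vanishes at time $T$ and
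\[
\|f\|_{L^\infty(0,T;L^2(\omega))}\le C\exp\big\{CT^{-\frac{\gamma}{1-\gamma}}\big\}\|y_0\|_{L^2(\Omega)}.
\]
The constant $C$ has the same dependence as in Theorem \ref{thm-spectral}.
\end{thm}

\begin{rem}
We comment on the scope of Theorem \ref{thm-control}.
\begin{enumerate}
\item It covers every measurable mixture of materials, isotropic or not, with conductivities in $[a,b]$ and $b<4a$. Nothing is assumed about the geometry of the phases.
\item In this class the cost does not depend on the medium. In particular, it is uniform in $\va$ for $A(x/\va)$ and $\rho(x/\va)$, with or without periodicity. Uniformity for an oscillating density was proved in dimension one by L\'opez--Zuazua \cite{LZ02}. The multidimensional result of Tebou \cite{Teb09} uses an additional control.
\item We do not settle null controllability for $K\ge2$, and we do not claim that the threshold is sharp. It comes from the H\"older exponent of quasiconformal maps in \eqref{radii}.
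\end{enumerate}
\end{rem}

\subsection{Strategies in the proof}

Our plan resembles that of Wang \cite{Wan26} on parabolic homogenization. Since the coefficients do not depend on time, one estimates the elliptic Green's function of $L-z$ with explicit dependence on $z$, and then returns to the evolution by functional calculus. The exponential off-diagonal decay of the resolvent, which drives \cite{Wan26}, also enters here. We use it to control high powers $L^ju$ locally by $u$.

In \cite{Wan26} the parameter stays away from the spectrum, whereas we need $z\in[0,\lambda]$. We therefore replace the boundary condition by a zero of order $N$ at one point and a pole of order less than $N$ at infinity. For $N$ slightly larger than $\lambda^{K/2}$, this problem is uniquely solvable for \emph{all real potentials} of size $\lambda$. The proof adapts the perforation and quasiconformal argument of Logunov--Malinnikova--Nadirashvili--Nazarov \cite{LMNN}.

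The main step converts this real statement into information for complex $z$. Unique solvability makes a determinant positive on a convex set of potentials. The determinant is affine in the strength of each rank-one potential. Writing $z\rho$ as an average of sparse potentials, we compare it with a polynomial with nonnegative coefficients and degree about $\lambda$. Logarithmic convexity then shows that the Green's function is exponentially close to a rational function of $z$ of degree about $N+\sqrt{N\lambda}$. This degree is sublinear when $K<2$.

Two facts from matrix theory suggested parts of the argument, although neither is used. Positive principal minors keep eigenvalues away from the negative axis \cite{Kel72}, and invertibility under all small real diagonal perturbations bounds cyclic products of entries \cite{Rum97}.

\subsection{Organization of this paper}

Section \ref{sec-pre} contains standard estimates and the localization lemma. Section \ref{sec-green} constructs the Green's functions, and Section \ref{sec-rational} gives their rational approximation. The theorems are proved in Section \ref{sec-proof}.

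\subsection{Notations and conventions}

\begin{itemize}
\item We identify $\R^2$ with $\C$ and write $B_s(x)$ for discs, with $B_s=B_s(0)$.
\item Constants $C,c>0$ may change from line to line. They depend on the coefficients only through the stated bounds, and never on $\lambda$, $\Lambda$, $N$ or the potential. We write $X\approx Y$ if $cY\le X\le CY$.
\item For an annulus $O$ and a weight $w>0$, we put
\[
\|u\|_{1,w}=\|u/w\|_{L^2(O)}+\|(\nabla u)/w\|_{L^2(O)}.
\]
For $g\in H^1(O)^*$, viewed as a distribution supported in $\ol O$, we let $\|g\|_{-1,w}$ be the norm dual to $\|\cdot\|_{1,1/w}$.
\end{itemize}

\section{Preliminaries}\label{sec-pre}

\subsection{Elliptic estimates and quasiconformal maps}

We use the Caccioppoli, Harnack and De Giorgi estimates for $P$, and the bound $C\log(4s/|x-y|)$ for its Dirichlet Green's function in a disc of radius $s$. We also use the following form of the capacity estimate; see \cite[Chapter 6]{HKM93}.

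\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} Let a compact set $X\subset B_s(x)$ meet every circle $\pa B_t(x')$, $0<t<\delta s$, for some $x'$. If $u\ge0$ solves $Pu=0$ in $B_{2s}(x)\setminus X$ and vanishes on $X$, then $u(x)\le(1-c_\delta)\sup u$.
\end{enumerate}
Here the hypothesis gives a lower bound for the capacity of $X$ by circular projection.

Given a length $\ell$ and a bounded real potential $V$, set
\[
\|V\|_*=\sup_x\int_{B_\ell(x)}|V(y)|\Big(1+\log\frac{\ell}{|x-y|}\Big)\ud y.
\]
If $\|V\|_*$ is small, the Green's function bound, a Neumann series and Schur's test give the following facts.

\begin{enumerate}[label=(E\arabic*),start=2]
\item\label{E2} Each disc of radius at most $2\ell$ carries a solution $\eta$ of $(P+V)\eta=0$ with $\frac12\le\eta\le2$ and $\eta=1$ at the center. If $(P+V)u=0$ there, then $\dv(\eta^2A\nabla(u/\eta))=0$. Hence $u/\eta$ obeys the maximum principle and De Giorgi's estimate.
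\item\label{E3} We have $\int|V|u^2\le\frac14\int A\nabla u\cdot\nabla u+C\ell^{-2}\int u^2$ for $u\in H^1(\C)$.
\end{enumerate}

The facts below can be found in \cite[Chapters 3, 5, 13 and 16]{AIM09}. Let $F$ be a $K$-quasiconformal homeomorphism of $\C$ fixing $0$ and $1$. Then $F$ is quasisymmetric, with a modulus depending only on $K$. On bounded sets,
\begin{equation}\label{qc}
c|x-x'|^K\le|F(x)-F(x')|\le C|x-x'|^{1/K},\qquad |F^{-1}(X)|\le C|X|^c.
\end{equation}
If $K^{-1}I\le A\le KI$ and $Pu=0$ in an open subset of $\C$, then $u=H\circ F$ with $F$ as above and $H$ harmonic. Indeed, $u$ and a local stream function form a $K$-quasiregular map. Its Beltrami coefficient does not depend on the choice of the stream function, and we extend this coefficient by zero. The flux of $A\nabla u$ across a closed curve equals that of $\nabla H$ across its image.

\subsection{Localization of powers}

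In the next lemma, $\|\cdot\|_X$ is the norm of $L^2(X,\rho\ud x)$.

\begin{lem}\label{lem-local}
Let $\omega'\Subset\omega$. If $\lambda$ is large, $k\ge1$ is an integer and $u\in E_\lambda$, then
\[
\max_{0\le j\le k}\|L^ju\|_{\omega'}\le(k\lambda)^{5k}\|u\|_\omega+(k\lambda)^{-k}\|u\|_\Omega.
\]
\end{lem}

\begin{proof}
Put $M=k\lambda$, $\zeta=M^4$ and $S=L(L+\zeta)^{-1}=I-\zeta(L+\zeta)^{-1}$. Let $\phi=c\sqrt\zeta\dist(\cdot,\omega')$, with $c$ so small that $A\nabla\phi\cdot\nabla\phi\le\zeta\rho/2$. Testing the resolvent equation gives $\|e^{-\phi}\zeta(L+\zeta)^{-1}e^{\phi}\|\le2$. We split $u=\mathbf 1_\omega u+\mathbf 1_{\Omega\setminus\omega}u$ and use $\|S\|\le1$ to obtain
\[
\|S^iu\|_{\omega'}\le\|u\|_\omega+3^ie^{-cM^2}\|u\|_\Omega.
\]
On $E_\lambda$ we have $\|S\|\le M^{-3}$, and for $j\ge1$,
\[
L^j=\zeta^jS^j(I-S)^{-j}=\zeta^j\sum_{i\ge j}\binom{i-1}{j-1}S^i.
\]
Using the first estimate for $i\le3k$ and the norm bound for $i>3k$, we find
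\[
\|L^ju\|_{\omega'}\le M^{4k}2^{3k+1}\big(\|u\|_\omega+27^ke^{-cM^2}\|u\|_\Omega\big)+M^{4k}(2M^{-3})^{3k}\|u\|_\Omega.
\]
Since $k\le M$ and $M$ is large, the lemma follows.
\end{proof}

\section{Existence and Estimates of Green's Functions}\label{sec-green}

In this section and the next, $K^{-1}I\le A\le KI$ on $\C$. Fix $K<K'<K_1$, a number $r\in(0,\frac14)$ and a large $R=R(K_1)$. Let
\[
O=\{r/2<|x|<4R\},
\]
and assume that $A=I$ outside $O$. Fix concentric annuli $O\Subset O_1\Subset O_2\Subset O_3\Subset\C\setminus\{0\}$. Let $\Lambda$ be a sufficiently large power of $4$, and let the length $\ell$ and the integer $N$ satisfy
\begin{equation}\label{param}
\ell=\Lambda^{-1/2},\qquad \Lambda^{K_1/2}\le N\le\Lambda^{K_1}.
\end{equation}
All potentials are real, bounded and supported in $\ol{O_2}$.

Let $\cX$ consist of the functions $u\in H^1_{\rm loc}(\C)$ that are harmonic near $0$ and $\infty$ and satisfy
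\begin{equation}\label{ends}
u=O(|x|^N)\ \text{ as }x\to0,\qquad u=O(|x|^{N-1})\ \text{ as }x\to\infty.
\end{equation}
For $-\Delta$, the Green's function of this problem is the classical truncated kernel $\Gamma_N(x/y)$, where
\[
\Gamma_N(\zeta)=\frac1{2\pi}\re\int_0^\zeta\frac{s^{N-1}}{1-s}\ud s
=-\frac1{2\pi}\Big(\log|1-\zeta|+\re\sum_{k=1}^{N-1}\frac{\zeta^k}k\Big).
\]

\subsection{The structure of the kernel}

\begin{prop}\label{prop-green}
There is $c_0>0$ such that the following holds whenever $\|V\|_*\le2c_0$. For every $g\in H^{-1}(\C)$ supported in $\ol{O_2}$, the equation $(P+V)u=g$ has a unique solution $T_Vg\in\cX$. For each $y\in O_2$, the kernel of $T_V$ has the form
\begin{equation}\label{formula}
G_V(x,y)=\varphi(x)\varphi(y)\,\Gamma_N\big(F(x)/F(y)\big).
\end{equation}
Here $\frac12\le\varphi\le2$, and $F$ is a $K'$-quasiconformal homeomorphism of $\C$ fixing $0$ and $1$. Both $\varphi$ and $F$ may depend on $y$.
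\end{prop}

\begin{proof}
Let $u$ satisfy \eqref{ends} and $(P+V)u=\iota\delta_y$, where $\iota\in\{0,1\}$. We show that $u$ equals $\iota$ times the right side of \eqref{formula}. Let $Z=\{u=0\}$.

\smallskip\noindent\emph{Step 1: removal of the potential.}
Fix a large $M=M(K')$. Choose a maximal family of points $x_j\in O_3$ such that the discs $B_{M\ell}(x_j)$ are disjoint from one another and from $Z\cup\{y\}$. We call the closed discs $\ol{B_\ell(x_j)}$ holes. Let $U$ be the complement in $\C$ of $Z$ and the holes.

Given $x\in\ol{O_2}$, choose $x'$ with $|x'-x|\le10M\ell$ and $|x'-y|\ge5M\ell$. By maximality, $B_{M\ell}(x')$ meets some $B_{M\ell}(x_j)$ or contains a point of $Z$. In the second case, \ref{E2} shows that every circle of radius less than $\ell$ about that point meets $Z$. In both cases \ref{E1} applies to a subset of $\C\setminus U$, with $s=20M\ell$.

Let $W$ be the Dirichlet Green potential of $|V|$ in $U\cap B_S$, where $S$ is large. Its supremum is its supremum over $\ol{O_2}$. Subtracting the Green potential in $U\cap B_{40M\ell}(x)$ and using \ref{E1}, we get
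\[
\sup W\le C\|V\|_*+(1-c)\sup W.
\]
Thus $W\le C\|V\|_*$ uniformly in $S$. Letting $S\to\infty$ and summing a Neumann series, we obtain $\varphi\in H^1_{\rm loc}(\C)$ such that
\[
(P+V)\varphi=0\text{ in }U,\qquad\varphi=1\text{ off }U,\qquad|\varphi-1|\le Cc_0.
\]

Let $\psi$ be a test function supported away from $y$ and the holes. Then $\psi u\in H^1_0(U)$. Test the equation of $u$ with $\psi\varphi$ and that of $\varphi$ with $\psi u$. Subtraction gives
\[
\int\varphi^2A\nabla(u/\varphi)\cdot\nabla\psi=\int(\varphi A\nabla u-uA\nabla\varphi)\cdot\nabla\psi=0.
\]
If instead $\psi=1$ near $y$, Green's identity gives the value $\iota\varphi(y)$. Choose $c_0$ so small that the eigenvalues of $\varphi^2A$ lie in $[1/K',K']$. Then
\[
u=\varphi\,(H\circ F)
\]
outside the holes and $y$, with $H$ harmonic and $F$ as in the statement.

Put $\zeta_y=F(y)$ and $f=2\pa_\zeta H$. If $\iota=1$, then $H$ is positive near $\zeta_y$ and so has a logarithmic singularity. If $\iota=0$, then $H$ is bounded there. Hence $f$ has at most a simple pole at $\zeta_y$, with residue $-\iota\varphi(y)/(2\pi)$.

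The order of a zero or a pole of a harmonic function is half the number of nodal arcs ending there. This number is preserved by $F$, and $H$ has polynomial growth by quasisymmetry. Therefore $f=O(|\zeta|^{N-1})$ at $0$ and $f=O(|\zeta|^{N-2})$ at infinity. It follows that
\[
\Theta(\zeta)=f(\zeta)(\zeta-\zeta_y)\zeta^{1-N}
\]
is holomorphic on the Riemann sphere outside the images of the holes.

\smallskip\noindent\emph{Step 2: there are no holes.}
Suppose otherwise. Put $\zeta_j=F(x_j)$ and $r_j=\max_{\pa B_\ell(x_j)}|F-\zeta_j|$. By quasisymmetry and the choice of $M$, we have $B_{10r_j}(\zeta_j)\subset F(B_{M\ell}(x_j))$. By \eqref{qc},
\begin{equation}\label{radii}
|\zeta_j|\approx1,\qquad r_j\ge r_*:=c\Lambda^{-K'/2}.
\end{equation}
The function $H$ has no zeros in $r_j<|\zeta-\zeta_j|<10r_j$. Harnack's inequality gives numbers $m_j>0$ with
\[
|H|\approx m_j,\qquad|f|\le Cm_j/r_j\qquad\text{for }2r_j\le|\zeta-\zeta_j|\le7r_j.
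\]
Let $m_*=\max_jm_j(|\zeta_j|-3r_j)^{1-N}$, and fix an index $j$ attaining this maximum. By the maximum principle, $|\Theta|\le Cm_*/r_*$ outside the discs $B_{3r_i}(\zeta_i)$.

Choose $\zeta'$ with $|\zeta'|=|\zeta_j|-5r_j$ and $|\zeta'-\zeta_j|\le6r_j$ so that the segment $[0,\zeta']$ stays at distance at least $cr_*$ from $\zeta_y$. Follow this segment from $\zeta'$ until it reaches $0$ or a circle $\pa B_{3r_i}(\zeta_i)$. Along the way, $|f|\le Cr_*^{-2}m_*|\zeta'|^{N-1}$. At the endpoint, either $H=0$ or $|H|\le Cm_i\le Cm_*|\zeta'|^{N-1}$. Consequently,
\[
m_j\le C|H(\zeta')|\le Cr_*^{-2}m_*|\zeta'|^{N-1}\le Cr_*^{-2}e^{-cNr_*}m_j.
\]
This is impossible for large $\Lambda$, because $Nr_*\ge c\Lambda^{(K_1-K')/2}$.

Hence $\Theta$ is constant. Its value is fixed by the residue at $\zeta_y$. Since $H(0)=0$, we obtain the claimed formula. In particular, $u=0$ when $\iota=0$.

\smallskip\noindent\emph{Step 3: existence.}
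Restrict the problem to a large disc. The condition at infinity says that the Fourier modes of order at least $N$ satisfy the exterior Dirichlet-to-Neumann relation on its boundary. The $2N-1$ lower modes of the Neumann data are free. If these are prescribed, the problem is a compact perturbation of a coercive variational problem and has index zero. Freeing them adds $2N-1$ unknowns. The condition at the origin adds $2N-1$ equations, namely the vanishing of the lower modes on a small circle. So the index is zero, and uniqueness implies existence.

The kernel is obtained as usual by correcting a cut-off local Green's function. Since $T_V(P+V)\psi=\psi$ for $\psi\in H^1_0(O_2)$, it also solves the homogeneous equation in $y\ne x$.
\end{proof}

With the map $F$ attached to $y$, define
\[
\sigma(x,y)=|F(x)/F(y)|^N,\qquad x,y\in O_2.
\]
Fix $h_0=\Lambda^{-C_0}$, where $C_0$ is an integer greater than $K_1^2+1$. The squares of the grid of mesh $h_0$ are called \emph{cells}.

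\begin{cor}\label{cor-sigma}
For $x,x',y\in O_2$ and $0<\delta<1$, the following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|G_V(x,y)|\le\Lambda\big(1+\big|\log|x-y|\big|\big)\sigma(x,y)$.
\item $\big|\{x\in O_2:|G_V(x,y)|\le\delta\sigma(x,y)\}\big|\le\Lambda^C\delta^c$.
\item $\sigma(y,y)=1$ and $e^{-CN}\le\sigma\le e^{CN}$. If $|x-x'|\le100h_0$, then $\sigma(x,y)\approx\sigma(x',y)$.
\item If $|x|\ge R|y|$, then $\sigma(x,y)\ge e^{2N}$.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (iii) and (iv) follow from \eqref{qc} and quasisymmetry; (iv) fixes $R$. On a compact annulus,
\[
|\Gamma_N(\zeta)|\le C|\zeta|^N\big(\log N+\big|\log|1-\zeta|\big|\big).
\]
To see this, use the integral formula for $|\zeta|\le1$ and the finite sum for $|\zeta|\ge1$. This proves (i).

For (ii), note that $|\nabla\Gamma_N|=|\zeta|^{N-1}/(2\pi|1-\zeta|)\ge c|\zeta|^N$. Outside $B_{\delta^{1/4}}(1)$, the gradient varies by at most a tenth of its size on discs of radius $c\delta^{1/4}/N$. In such a disc, the set $\{|\Gamma_N|\le4\delta|\zeta|^N\}$ meets each line parallel to the gradient at the center in a set of length at most $C\delta$. Its total area is therefore at most $C(\delta^{1/2}+N\delta^{3/4})$. Now apply \eqref{qc}.
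\end{proof}

\subsection{A common weight}

The size $\sigma(\cdot,y)$ involves a different map for each pole. We next dominate all these sizes by a single weight, with only a polynomial loss.

\begin{prop}\label{prop-weight}
If $\|V\|_*\le c_0$, there is a weight $w$ on $O$ with $|\nabla\log w|\le C/h_0$ and $\sup w\le e^{CN}\inf w$ such that
\begin{equation}\label{weighted}
\|T_Vg\|_{1,w}\le\Lambda^C\|g\|_{-1,w}.
\end{equation}
Moreover,
\begin{equation}\label{decay}
w(x)\le\Lambda^Ce^{-2N}w(y)\qquad\text{if }|x|\le1\text{ and }|y|\ge R.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: choice of the weight.}
For cells $Q,Q'\subset O_2$, set
\[
\kappa(Q')=\exp\{-\dist(Q',O_1)/h_0\},\qquad\tau(Q,Q')=\kappa(Q')\sup_{Q\times Q'}\sigma.
\]
Brouwer's theorem, applied on a simplex, gives $\nu>0$ and positive numbers $w_Q$ with
\begin{equation}\label{maxplus}
\max_{Q'}\tau(Q,Q')w_{Q'}=\nu w_Q\quad\text{for every }Q.
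\end{equation}
By Corollary \ref{cor-sigma}(iii), the ratio of any two $w_Q$ is at most $e^{CN}$. It is bounded for cells at distance at most $50h_0$.

\smallskip\noindent\emph{Step 2: $\nu\le\Lambda^C$.}
We may assume $\nu\ge\Lambda$. All exponents $C$ in this step are independent of $\nu$. Following the maximizers in \eqref{maxplus}, we find distinct cells $Q_i$, indexed modulo some $n\le\Lambda^C$, such that
\[
\tau(Q_{i+1},Q_i)w_i=\nu w_{i+1},\qquad w_i=w_{Q_i}.
\]
This forces $\kappa(Q_i)\ge e^{-CN}$. Hence $Q_i$ lies within $CNh_0$ of $O_1$ and is far from $\pa O_2$. Also $\dist(Q_i,Q_{i+1})\ge20h_0$, since otherwise $\nu\le C$. Put $\alpha_i=\kappa(Q_i)w_i\le w_i$. By \eqref{maxplus},
\begin{equation}\label{upper}
\alpha_j\sigma(x,y)\le C\nu w_i\qquad\text{if }\dist(x,Q_i)\le10h_0\text{ and }\dist(y,Q_j)\le10h_0.
\end{equation}

By Corollary \ref{cor-sigma}(ii) and (iii), there are $x_i'\in Q_{i+1}$ and $y_i'\in Q_i$ with
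\[
\alpha_i|G_V(x_i',y_i')|\ge\Lambda^{-C}\nu w_{i+1}.
\]
By \eqref{upper} and \ref{E2}, a bound of this form persists when $y_i'$ is replaced by any point of a disc $D_i\subset B_{h_0}(y_i')$ of radius $\Lambda^{-C}$. Parts (i) and (iii) of the corollary then give $\alpha_i\sigma\ge\Lambda^{-C}\nu w_{i+1}$ on $D_{i+1}\times D_i$.

Choose $y_i\in D_i$ independently and uniformly. By part (ii) and a union bound, some choice satisfies
\[
\alpha_i|G_V(y_{i+1},y_i)|\ge\Lambda^{-C}\nu w_{i+1},\qquad|y_i-y_j|\ge\Lambda^{-C}\quad(i\ne j).
\]
Next choose $\xi_j\in[-1,1]$ independently and uniformly. Another union bound gives a choice with
\begin{equation}\label{large}
\Big|\sum_{j\ne i}\xi_j\alpha_jG_V(y_i,y_j)\Big|\ge\Lambda^{-C}\nu w_i\quad\text{for all }i.
\end{equation}

Let $\eta_j$ be the positive solution in \ref{E2} centered at $y_j$. For a small radius $\delta$, define
\[
g=\sum_j\frac{\xi_j\alpha_j}{\pi\delta^2\eta_j}\mathbf 1_{B_\delta(y_j)},\qquad u=T_Vg.
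\]
For $i\ne j$, De Giorgi's estimate applies to $G_V(x,y)/(\eta_i(x)\eta_j(y))$ in each variable. On $B_\delta(y_i)$, therefore, $u/\eta_i$ differs from the sum in \eqref{large} by at most
\[
\Lambda^C\delta^c\nu w_i+C\Lambda|\log\delta|\,w_i.
\]
The second term accounts for the source at $y_i$, where $\sigma\approx1$.

Take $\delta$ to be a sufficiently large fixed negative power of $\Lambda$. If $\nu$ exceeds a sufficiently large power of $\Lambda$, we obtain
\[
|u|\ge\Lambda^{-C}\nu w_i\ge|g|\quad\text{on each }B_\delta(y_i).
\]
Set $V'=-g/u$ on these discs and $V'=0$ elsewhere. Then $\|V'\|_*\le C\ell^2\le c_0$, and $u\in\cX$ is a nonzero solution of $(P+V+V')u=0$. This contradicts Proposition \ref{prop-green}.

\smallskip\noindent\emph{Step 3: conclusion.}
Define $\log w$ by mollifying $\sum_Q\mathbf 1_Q\log w_Q$ at scale $h_0$. Then
\[
\sigma(x,y)\le\Lambda^Cw(x)/w(y)\quad\text{on }O_1\times O_1.
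\]
With Corollary \ref{cor-sigma}(iv), this gives \eqref{decay}. By part (i), $T_V$ has norm at most $\Lambda^C$ on $L^2(O_1,w^{-2}\ud x)$. Its adjoint has the same bound on $L^2(O_1,w^2\ud x)$, and $(P+V)T_V^*f=f$ in $O_1$. Caccioppoli's inequality and \ref{E3} give
\[
\|T_V^*f\|_{1,1/w}\le\Lambda^C\|wf\|_{L^2(O_1)}.
\]
By duality, $\|(T_Vg)/w\|_{L^2(O_1)}\le\Lambda^C\|g\|_{-1,w}$. A second use of Caccioppoli's inequality proves \eqref{weighted}.
\end{proof}

\section{Rational Approximation of Green's Functions}\label{sec-rational}

We keep the setting of Section \ref{sec-green}, and let $\mu\le\rho\le\mu^{-1}$ in $O$. For large $\lambda$, take $\Lambda$ with
\begin{equation}\label{Lambda}
\lambda\log^2\lambda\le\Lambda<4\lambda\log^2\lambda.
\end{equation}
The squares of the grid of mesh $\ell$ that meet $\{r\le|x|\le3R\}$ are called \emph{blocks}. Their number is $m\approx\Lambda$, and their union is $\Sigma\Subset O$. For real $|z|\le200\lambda$ we have $\|z\rho\mathbf 1_\Sigma\|_*\le c_0$. We may thus define
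\[
T(z)=T_{-z\rho\mathbf 1_\Sigma}:H^1(O)^*\to H^1(O).
\]

\begin{prop}\label{prop-rational}
Let $J=(N+\sqrt{N\Lambda})\log\Lambda$. There are a real polynomial $p$ and an operator-valued polynomial $\cQ$, both of degree at most $CJ$, such that for $z\in[0,\lambda]$,
\[
\lambda^{-CJ}\le p(z)\le\lambda^{CJ},\qquad\|T(z)\|\le e^{CN},\qquad\Big\|T(z)-\frac{\cQ(z)}{p(z)}\Big\|\le e^{-N}.
\]
\end{prop}

The proof requires two lemmas.

\subsection{Potentials of finite rank}

Let $h=\Lambda^{-C_1}$ and $\va=\Lambda^{-C_2}$, where the integers $C_0\ll C_1\ll C_2$ are fixed below. Divide $\Sigma$ into squares $S_i$ of side $h$ and center $x_i$. Set
\[
a_i=\int_{S_i}\rho,\qquad b_i=\frac{\mathbf 1_{B_\va(x_i)}}{\pi\va^2},\qquad\av u_i=\int b_iu,\qquad\Pi_iu=\av u_ib_i.
\]
Poincar\'e's inequality on dyadic discs gives
\[
\|u-\av u_i\|_{L^2(S_i)}\le Ch|\log\va|\,\|\nabla u\|_{L^2(S_i)}.
\]
Hence the operator $\cE=\rho\mathbf 1_\Sigma-\sum_ia_i\Pi_i$ is a sum of local forms satisfying
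\begin{equation}\label{Esmall}
\Big|\int_{S_i}\rho\big(u\psi-\av u_i\av\psi_i\big)\Big|\le h^{1/2}\|u\|_{H^1(S_i)}\|\psi\|_{H^1(S_i)}.
\end{equation}
For $z\in\C$ and a vector $v=(v_i)$, define
\[
P_{z,v}=P-z\cE-\sum_iv_i\Pi_i.
\]
With $a=(a_i)$, we have the exact identity $P_{z,za}=P-z\rho\mathbf 1_\Sigma$.

Put $\beta=c_1/|\log\va|$, where $c_1$ is small. A real vector $v$ is \emph{admissible} if $\sum|v_i|\le\beta$ in each block. Let $n(v)$ be the number of its nonzero entries.

\begin{lem}\label{lem-finite}
For admissible $v$ and complex $|z|\le\Lambda$, the operator $P_{z,v}$ has an inverse $T_{z,v}$ with values in $\cX$. Its norm from $H^1(O)^*$ to $H^1(O)$ is at most $e^{CN}$. The determinant
\[
D(z,v)=\det\big(\delta_{ij}-\av{T_{z,0}b_j}_iv_j\big)
\]
is positive if $z$ is real, and
\begin{equation}\label{Dcompare}
e^{-n(v)/\Lambda^2}D(0,v)\le|D(z,v)|\le e^{n(v)/\Lambda^2}D(0,v).
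\end{equation}
\end{lem}

\begin{proof}
Let $\psi_i\in H^1_0(B_{h/2}(x_i))$ solve $P\psi_i=b_i$. Both $\sup\psi_i$ and $\|\nabla\psi_i\|_{L^2}^2$ are at most $C|\log\va|$. Set
\[
\eta_i=1+v_i(\psi_i-\av{\psi_i}_i),\qquad V=-\sum_iv_ib_i/\eta_i.
\]
If $c_1$ is small, then $\frac12\le\eta_i\le2$, $\|\nabla\eta_i\|_{L^2}\le1$ and $\|V\|_*\le c_0$. Let $w$ be the weight given by Proposition \ref{prop-weight} for $V$. In what follows, the exponents $C$ do not depend on $C_1$ or $C_2$.

Suppose that $u\in\cX$ and $P_{0,v}u=g$. The function $u_i=u-\av u_i\eta_i$ satisfies $Pu_i=g$ in $B_{h/2}(x_i)$ and $\av{u_i}_i=0$. Moreover,
\begin{equation}\label{compare}
(P+V)u=g-\sum_iv_ib_iu_i/\eta_i.
\end{equation}
For any $\psi\in H^1(O)$, Poincar\'e's inequality on dyadic discs gives
\begin{equation}\label{trace}
\av{|\psi|^2}_i^{1/2}\le\Lambda^C\|\psi\|_{H^1(B_{h_0}(x_i))}.
\end{equation}
Split $u_i$ into a solution of the homogeneous equation and a function in $H^1_0(B_{h/2}(x_i))$. De Giorgi's estimate and the energy estimate yield
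\[
\av{|u_i|^2}_i^{1/2}\le C\|\nabla u_i\|_{L^2(B_\va(x_i))}
\le Cw(x_i)\big(\Lambda^C(\va/h)^c\|u\|_{1,w}+\|g\|_{-1,w}\big).
\]
We apply \eqref{weighted} to \eqref{compare}, using \eqref{trace} and $\sum|v_i|\le C\Lambda$. This gives
\[
\|u\|_{1,w}\le\Lambda^C\|g\|_{-1,w}+\Lambda^C(\va/h)^c\|u\|_{1,w}.
\]
The last term is absorbed when $C_2-C_1$ is large. Since $P_{0,v}$ has index zero, it is invertible. By \eqref{Esmall}, the term $z\cE$ is absorbed when $C_1$ is large. Therefore
\begin{equation}\label{Tzv}
\|T_{z,v}g\|_{1,w}\le\Lambda^C\|g\|_{-1,w},
\end{equation}
which also gives the unweighted bound.

Invertibility implies $D(z,v)\ne0$. The admissible set is convex and $D(z,0)=1$, so $D(z,v)>0$ for real $z$. The resolvent identity gives
\[
\frac{\pa_zD(z,v)}{D(z,v)}=-\Tr\big[\cE(T_{z,v}-T_{z,0})\big],
\]
and $T_{z,v}-T_{z,0}$ has rank at most $n(v)$.

Decompose $\cE$ according to cells $Q$. The weights for $v$ and for $0$ may differ, but each is comparable to a constant on $Q$. By \eqref{Tzv}, both inverses have norm at most $\Lambda^C$ from $H^1(Q)^*$ to $H^1(Q)$. Using \eqref{Esmall} and summing over the cells, we bound the trace by $n(v)\Lambda^Ch^{1/2}$. This is at most $n(v)\Lambda^{-3}$ for large $C_1$. Integration in $z$ proves \eqref{Dcompare}.
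\end{proof}

\subsection{A convex majorant}

By Cramer's rule, $D(z,v)$ and $D(z,v)T_{z,v}$ extend to polynomials in $v$ that are affine in each $v_i$ and holomorphic in $|z|<\Lambda$. Indeed, each matrix element of the second function is a bordered determinant in which $v_i$ occurs in only one column. Denote their values at $v=za$ by $D_*(z)$ and $T_*(z)$. For real $|z|\le200\lambda$ we have $T_*(z)=D_*(z)T(z)$.

Set
\[
q=\lceil\log^2\Lambda\rceil,\qquad d=qm,\qquad\Lambda'=\frac{\mu\beta\Lambda}{100},\qquad t=\frac z{\Lambda'},\qquad s=\log\frac{1+t}{1-t}.
\]
By \eqref{Lambda}, $\lambda/\Lambda'\to0$. Thus $|t|\le\frac12$ for $|z|\le200\lambda$.

\begin{lem}\label{lem-convex}
There is a smooth convex function $\psi$ on $\R$, with $0\le\psi'\le d$, such that for complex $|z|\le200\lambda$,
\[
|D_*(z)|+e^{-CN}\|T_*(z)\|\le C\Big|\frac{1-t}2\Big|^de^{\psi(\re s)}.
\]
If $z$ is also real, then $D_*(z)\ge c\big(\frac{1-t}2\big)^de^{\psi(s)}$.
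\end{lem}

\begin{proof}
Let $\Phi(z,v)$ be either $D(z,v)$ or $e^{-CN}D(z,v)T_{z,v}$. Since $d\le\Lambda^2$, Lemma \ref{lem-finite} gives
\begin{equation}\label{Phibound}
\|\Phi(z,v)\|\le e^{n(v)/d}D(0,v)\quad\text{for admissible }v.
\end{equation}
Put $\pi_i=\mu q\Lambda a_i/100\le\frac12$. In each block, $\sum\pi_i\le q/100$. Let $v_i$ take the values
\[
0,\quad\frac\beta q,\quad-\frac\beta q
\qquad\text{with weights}\qquad
1-\pi_i,\quad\pi_i\frac{1+t}2,\quad\pi_i\frac{1-t}2,
\]
and let $W_t(v)$ be the product of these weights over $i$. For each $i$, the weights sum to one and the weighted mean of $v_i$ is $za_i$. Since $\Phi$ is affine in each $v_i$,
\begin{equation}\label{average}
\Phi(z,za)=\sum_vW_t(v)\Phi(z,v).
\end{equation}
Call a block \emph{crowded} if it contains more than $q$ nonzero entries. Call $v$ \emph{sparse} if no block is crowded. Sparse vectors are admissible and satisfy $n(v)\le d$. Their contribution to \eqref{average} has norm at most $eY(t)$, where
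\[
Y(t)=\sum_{v\text{ sparse}}|W_t(v)|D(0,v).
\]

For any other $v$, let $v^\circ$ be obtained by setting all entries in crowded blocks to zero. Consider a crowded block with $k$ nonzero entries. We interpolate each of these variables between $-\beta/k$ and $\beta/k$. The interpolation coefficients have modulus at most $\frac12(1+k/q)\le\frac12(2k/q)$.

Do this in all crowded blocks at once. Every vertex of the resulting box is admissible, and the mean of $D(0,\cdot)$ over the vertices is $D(0,v^\circ)$. By \eqref{Phibound},
\[
\|\Phi(z,v)\|\le e\,D(0,v^\circ)\prod_{\text{crowded blocks}}(4k/q)^k.
\]
Relative to the weight of an empty block, the total absolute weight of the configurations with $k$ nonzero entries in that block is at most $(4q/100)^k/k!$. Furthermore,
\[
\sum_{k>q}\frac{(4q/100)^k}{k!}\Big(\frac{4k}q\Big)^k\le\sum_{k>q}\Big(\frac{16e}{100}\Big)^k\le2^{-q}.
\]
The vectors that are not sparse thus contribute at most $e\big((1+2^{-q})^m-1\big)Y(t)$, which is less than $Y(t)/10$ for large $\Lambda$. Hence $\|\Phi(z,za)\|\le3Y(t)$. For real $z$ all weights are nonnegative, and \eqref{Dcompare} gives
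\[
D_*(z)\ge\big(e^{-1}-\tfrac1{10}\big)Y(t).
\]

Finally, $Y(t)$ is a polynomial in $X_\pm=|1\pm t|/2$ with nonnegative coefficients and degree at most $d$. Multiply each monomial by a power of $X_++X_-$ to obtain a homogeneous polynomial $\Psi$ of degree $d$. Since $X_++X_-\ge1$, we have $Y(t)\le\Psi(X_+,X_-)$, with equality for real $t$. The function $\psi(s)=\log\Psi(e^s,1)$ has all the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop-rational}}

The bound on $T(z)$ follows from Proposition \ref{prop-weight}. For a dyadic interval $I\subset[0,\lambda]$ with center $z_I$, put $s_I=s(z_I)$ and $\delta_I=300|I|/\Lambda'$. Then $|s-s_I|\le\delta_I$ on the disc $B_{100|I|}(z_I)$. Call $I$ \emph{flat} if
\[
\delta_I\big(\psi'(s_I+\delta_I)-\psi'(s_I-\delta_I)\big)\le N.
\]
For a fixed value $\delta$ of $\delta_I$, the intervals $[s_I-\delta,s_I+\delta]$ have bounded overlap. Since $0\le\psi'\le d$, at most $C\min\{\delta^{-1},\delta d/N\}$ of the corresponding $I$ fail to be flat. We sum over the dyadic values of $\delta$. It follows that the maximal flat intervals partition $[0,\lambda]$ into at most $1+C\sqrt{d/N}$ pieces. Each has length at least $\min\{\lambda,c\Lambda'N/d\}\ge1$.

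For each such $I$, multiply $D_*$ and $T_*$ by
\[
\Big(\frac{1-t}2\Big)^{-d}\exp\{-\psi(s_I)-\psi'(s_I)(s-s_I)\},
\]
and call the products $D_I$ and $T_I$. By Lemma \ref{lem-convex} and flatness, they are holomorphic and bounded by $e^{CN}$ in $B_{100|I|}(z_I)$. On the real diameter of this disc, $T_I=D_IT$, and convexity gives $D_I\ge c$.

Let $\widetilde D_I$ and $\widetilde T_I$ be their Taylor polynomials at $z_I$ of degree $k=C_3N$, where $C_3$ is a large integer. For $z\in[0,\lambda]$, put
\[
x_I=\frac{z-z_I}{|I|},\qquad\theta_I=(1+x_I^2)^{-k}.
\]
If $|x_I|\le10$, the Taylor errors are at most $e^{CN}10^{-k}$. If $|x_I|>10$, then
\[
\theta_I\big(|\widetilde D_I|+\|\widetilde T_I\|\big)\le e^{CN}\Big(\frac{1+|x_I|}{1+x_I^2}\Big)^k\le e^{CN}9^{-k}.
\]
For the interval containing $z$, we have $\theta_I\ge(4/5)^k$. Therefore, with $C$ independent of $C_3$,
\[
\sum_I\theta_I\widetilde D_I\ge c(4/5)^k-e^{CN}9^{-k},\qquad
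\Big\|\sum_I\theta_I\big(\widetilde T_I-\widetilde D_IT(z)\big)\Big\|\le e^{CN}9^{-k}.
\]
For large $C_3$, the quotient $\sum\theta_I\widetilde T_I/\sum\theta_I\widetilde D_I$ is thus within $e^{-N}$ of $T(z)$.

Multiply its numerator and denominator by $\prod_I(1+x_I^2)^k$ to obtain $\cQ$ and $p$. Their degrees are at most $CN(1+\sqrt{d/N})\le CJ$. The bounds on $p$ follow from $1\le1+x_I^2\le2\lambda^2$. \qed

\section{Spectral Inequality and Null Controllability}\label{sec-proof}

We return to $\Omega$. Choose $K_1>K$ such that
\[
\max\Big\{\frac12+\frac{K_1}4,\ \frac{K_1}2\Big\}<\gamma.
\]
With $\Lambda$ as in \eqref{Lambda}, put
\[
N_0=\lceil\Lambda^{K_1/2}\rceil,\qquad J_0=(N_0+\sqrt{N_0\Lambda})\log\Lambda.
\]
Then $J_0\log\lambda\le C\lambda^\gamma$. Fix discs $\omega_0\Subset\omega_1\Subset\omega$.

Let $\cR_C$ be the class of operator-valued rational functions $\cQ/p$ such that $\cQ$ and $p$ have degree at most $CJ_0$ and
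\[
\lambda^{-CJ_0}\le p\le\lambda^{CJ_0},\qquad\|\cQ/p\|\le e^{CN_0}\qquad\text{on }[0,\lambda].
\]
Sums and compositions of two such functions belong to the class with a larger $C$.

A relatively open set $U\subset\ol\Omega$ is \emph{recoverable} if, for every integer $M\ge1$, there are $C$ and $\lambda_0$ with the following property. For all $\lambda\ge\lambda_0$ and all coefficients satisfying \eqref{ell} and \eqref{contrast}, there is $S\in\cR_C$, with values in the operators from $H^1(\omega_0)$ to $H^1(U\cap\Omega)$, such that
\begin{equation}\label{recover}
\big\|\phi-S(z)(\phi|_{\omega_0})\big\|_{H^1(U\cap\Omega)}\le e^{-MN_0}
\end{equation}
for every normalized eigenfunction $\phi$ of $L$ with eigenvalue $z\le\lambda$.

\begin{lem}\label{lem-recover}
The set $\ol\Omega$ is recoverable.
\end{lem}

\begin{proof}
Let $\mathcal U$ be the union of all recoverable sets. It is relatively open and contains $\omega_0$. By a partition of unity, every compact subset of $\mathcal U$ has a recoverable neighborhood. Since $\ol\Omega$ is connected, it suffices to show that $\mathcal U$ is closed.

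Let $x_*\in\ol{\mathcal U}$. After a linear change of variables, \eqref{contrast} reads $K^{-1}I\le A\le KI$ near $x_*$. If $x_*\in\pa\Omega$, rotate and flatten the boundary by a $C^1$ map whose differential is close to the identity. Then extend the coefficients by reflection and the eigenfunctions by odd reflection. In either case the eigenfunctions solve $(P-z\rho)\phi=0$ in a full neighborhood of $x_*$. The constant $K$ is replaced by a number that is still less than $K_1$, and the density remains bounded above and below.

Choose an interior point of $\mathcal U$ close to $x_*$ as the origin, and rescale. We may assume that the equation holds in $B_{4R}$, that $x_*\in B_1$, and that $B_{3r}$ is recoverable for some $r\in(0,\frac14)$. Replace $A$ by $I$ outside $O$. Given $M$, apply Sections \ref{sec-green} and \ref{sec-rational} with $N=(M+2)N_0$.

Let $\chi$ be a cutoff supported in $\{r\le|x|\le3R\}$ and equal to one on $\{2r\le|x|\le R\}$. Then
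\[
(P-z\rho\mathbf 1_\Sigma)(\chi\phi)=-\dv(\phi A\nabla\chi)-A\nabla\phi\cdot\nabla\chi
=\mathcal C_{\rm in}\phi+\mathcal C_{\rm out}\phi.
\]
The last two terms are supported in $\{|x|\le2r\}$ and $\{|x|\ge R\}$, respectively. Since $\chi\phi\in\cX$,
\[
\chi\phi=T(z)\mathcal C_{\rm in}\phi+T(z)\mathcal C_{\rm out}\phi.
\]
We have $\|\phi\|_{H^1}\le C\sqrt\lambda$. By \eqref{weighted} and \eqref{decay}, the last term has norm at most $\lambda^Ce^{-2N}$ in $H^1(O\cap B_1)$.

In the first term, replace $T(z)$ by the rational function of Proposition \ref{prop-rational}. The error is at most $C\sqrt\lambda e^{-N}$. Next replace $\phi|_{B_{3r}}$ by its approximation \eqref{recover}, with $M'$ in place of $M$. This adds an error $e^{CN-M'N_0}$, which is at most $e^{-N}$ for large $M'$. Hence the part of $\ol\Omega$ in $\{2r<|x|<1\}$ is recoverable. Since $B_{3r}$ is recoverable too, $x_*\in\mathcal U$.
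\end{proof}

\subsection{Proof of Theorem \ref{thm-spectral}}

Since $E_\lambda$ increases with $\lambda$, we may assume that $\lambda$ is large. We use the norms of Lemma \ref{lem-local}. Apply Lemma \ref{lem-recover} with $M=1$, and write $S=\cQ/p$ and $\cQ(z)=\sum_j\cQ_jz^j$. The polynomial $\cQ$ has degree at most $CJ_0$ and norm at most $\lambda^{CJ_0}$ on $[0,\lambda]$. Lagrange interpolation at equally spaced points gives $\|\cQ_j\|\le\lambda^{CJ_0}$.

Let $u=\sum_ic_i\phi_i\in E_\lambda$, where the $\phi_i$ are orthonormal eigenfunctions with eigenvalues $\lambda_i$. Multiply \eqref{recover} by $|c_i|p(\lambda_i)$ and sum. The min-max principle gives $\dim E_\lambda\le C\lambda$, so
\[
\Big\|p(L)u-\sum_j\cQ_j\big((L^ju)|_{\omega_0}\big)\Big\|_\Omega
\le Ce^{-N_0}\sum_i|c_i|p(\lambda_i)\le\frac12\|p(L)u\|_\Omega.
\]
Caccioppoli's inequality gives
\[
\|L^ju\|_{H^1(\omega_0)}\le C\|L^ju\|_{\omega_1}+C\|L^{j+1}u\|_{\omega_1}.
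\]
Together with $p\ge\lambda^{-CJ_0}$, this yields
\[
\|u\|_\Omega\le\lambda^{C_4J_0}\max_{j\le C_4J_0}\|L^ju\|_{\omega_1}.
\]
Apply Lemma \ref{lem-local} with $k=\lceil2C_4J_0\rceil$ and absorb the remainder. We obtain
\[
\|u\|_\Omega\le\exp\{CJ_0\log\lambda\}\|u\|_\omega,
\]
which proves \eqref{spectral}. \qed

\subsection{Proof of Theorem \ref{thm-control}}

We use Miller's form \cite{Mil10} of the Lebeau--Robbiano argument. It suffices to treat $T\le1$. Let $u(t)=e^{-tL}u_0$ and $0<s\le1$. For $t\in[\frac32s,2s]$, the component of $u(t)$ orthogonal to $E_\lambda$ has norm at most $e^{-\lambda s/2}\|u(s)\|_\Omega$. Apply \eqref{spectral} to the other component and average in $t$. This gives
\[
\|u(2s)\|_\Omega\le Ce^{C\lambda^\gamma}\Big(\frac1s\int_s^{2s}\|u(t)\|_\omega\ud t+e^{-\lambda s/2}\|u(s)\|_\Omega\Big).
\]
Put $\alpha=\gamma/(1-\gamma)$ and $\lambda=(M/s)^{1+\alpha}$. Then $\lambda^\gamma=M^\alpha s^{-\alpha}$ and $\lambda s=M^{1+\alpha}s^{-\alpha}$. Let $\Xi(s)=\exp\{-C_5M^\alpha s^{-\alpha}\}$. Choosing first $C_5$ and then $M$ large, we get
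\[
\Xi(s)\|u(2s)\|_\Omega-\Xi(s/2)\|u(s)\|_\Omega\le\int_s^{2s}\|u(t)\|_\omega\ud t.
\]
Summing over $s=2^{-j}T$, $j\ge1$, we conclude that
\[
\|e^{-TL}u_0\|_\Omega\le\exp\{CT^{-\alpha}\}\int_0^T\|e^{-tL}u_0\|_\omega\ud t.
\]
By the Hahn--Banach theorem, there is $f\in L^\infty(0,T;L^2(\omega))$, with the stated bound, such that
\[
\int_0^T\!\!\int_\omega f(t)\,e^{-(T-t)L}u_0\ud x\ud t=-\int_\Omega\rho\,y_0\,e^{-TL}u_0\ud x
\qquad\text{for all }u_0\in L^2(\Omega).
\]
By Duhamel's formula, this identity says that $y(\cdot,T)=0$. \qed

\end{document}
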